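\documentclass[11pt,reqno]{amsart}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\YM}{\operatorname{YM}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Stable Yang--Mills Connections on the Four-Sphere]{Stable Yang--Mills Connections on the Four-Sphere with Arbitrary Structure Group}
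\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a compact simple Lie group. We show that every weakly stable Yang--Mills connection on a principal $G$-bundle over the round $S^4$ is self-dual or anti-self-dual. This was known for $\SU(2)$ and $\SU(3)$, and for irreducible connections. We deduce it from a sharp lower bound for the Morse index, valid for every compact structure group. We also construct stable Yang--Mills cones in $\BR^5$ which show that stability cannot be weakened to cone stability.
\end{abstract}
\tableofcontents

\section{Introduction}
In 1979, Bourguignon, Lawson, and Simons \cite{BLS79,BL81} began the study of stable Yang--Mills connections on spheres. On $S^4$, a self-dual or anti-self-dual connection, also called an instanton, minimizes the energy on its bundle. They proved the converse for the groups $\SU(2)$, $\SU(3)$, and $\operatorname{U}(2)$: a Yang--Mills connection with nonnegative second variation is an instanton. Some stability assumption is needed, since there are non-minimal solutions even for $\SU(2)$ \cite{SSU89,Bor92}.

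This raised the question of what happens for other groups. Taubes \cite{Tau83} found a second approach, which bounds the Morse index of a non-minimal $\SU(2)$ solution from below in terms of its charge. Stern \cite{Ste10} allowed any compact group. He showed that for a local minimizer on a compact homogeneous four-manifold, the self-dual and anti-self-dual parts of the curvature lie in two commuting parallel subbundles of the adjoint bundle. Most recently, Ge and Xiao \cite{GX26} proved that for a simple group, a weakly stable \emph{irreducible} connection on $S^4$ is an instanton.

These results leave a large family undecided. Take two commuting subgroups of $G$, and put a self-dual connection in one and an anti-self-dual connection in the other. The sum is a Yang--Mills connection which is not an instanton, and it satisfies the conclusion of Stern's theorem. Homogeneous solutions that are not stable were found long ago \cite{Ito81}, but the family depends on arbitrarily many parameters. Each member minimizes the energy among connections with the same reduction, so no variation built from its curvature can destabilize it. We show that all of them are unstable, and more generally:

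\begin{theorem}\label{main}
Let $G$ be a compact simple Lie group. Every weakly stable Yang--Mills connection on a principal $G$-bundle over the round $S^4$ is self-dual or anti-self-dual.

For any compact connected $G$, a Yang--Mills connection on $S^4$ is weakly stable if and only if the component of its curvature in each simple ideal of $\fg$ is self-dual or anti-self-dual. In that case it is an absolute minimizer on its bundle.
\end{theorem}

\begin{remark}
In other words, for no compact gauge group does the Yang--Mills functional on $S^4$ have a local minimum above the absolute one. By Uhlenbeck's removable singularity theorem \cite{Uhl82}, Theorem \ref{main} also covers connections of finite energy on $\BR^4$.
\end{remark}

We will deduce Theorem \ref{main} from an estimate for the Morse index $\ind(A)$. Let $\fg_P$ be the adjoint bundle. For $p\in S^4$, let $\fz^\pm_p\subseteq(\fg_P)_p$ be the centralizer of the components of $F_A^\pm(p)$, and set
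\begin{align}
\fm_p^\pm=(\fz_p^\pm)^\perp=\sum_{i,j}\,[F^\pm_{ij}(p),(\fg_P)_p].
\end{align}
Let $r_A(p)$ be the rank of the inner product, viewed as a bilinear form on $\fm_p^+\times\fm_p^-$.

\begin{theorem}\label{indexthm}
Let $G$ be a compact connected Lie group and let $A$ be a Yang--Mills $G$-connection on $S^4$. For every $p\in S^4$,
\begin{align}\label{indexbound}
\ind(A)\geq\tfrac14\,r_A(p).
\end{align}
If $G$ is simple and $\fz_p^+=\fz_p^-=0$ at some point $p$, then
\begin{align}\label{chargebound}
\ind(A)\geq h^\vee|k|+\tfrac14\dim G,
\end{align}
where $h^\vee$ is the dual Coxeter number of $G$ and $k$ is the instanton number of the bundle.
\end{theorem}

\begin{remark}
In Section \ref{examples} we find connections of every index for which \eqref{indexbound} is an equality. The bound \eqref{chargebound} is a version of Taubes' estimate for all simple groups. We do not know whether the index must grow with $|k|$ for every non-instanton when the assumption on the centralizers is dropped.
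\end{remark}

Our argument has a parallel in the work of Krantz \cite{Kra26a,Kra26b} on harmonic maps $S^2\to G$. He takes as his variation a flag factor of Burstall and Rawnsley \cite{BR90}, which is produced by the Cauchy--Riemann operator attached to the map. Its second variation can be computed exactly and reduces to a degree. What remains is a question about the Lie algebra.

In dimension four we use a quaternionic analogue of the Cauchy--Riemann operator, the Dirac operator coupled to $A$. A harmonic spinor gives a variation, as in \cite{Tau83}. The difficulty is that the relevant Dirac index can vanish, and then there need not be any harmonic spinors. We therefore let the spinor have a pole at $p$. The resulting one-form is too singular to be a variation, but its singular part turns out to be an infinitesimal gauge transformation, which we subtract. We then compute the second variation exactly. After averaging over the quaternionic symmetry, it reduces to a residue at $p$. This residue is a trace-free quadratic form built from $F_A^+(p)$, and a dimension count gives Theorem \ref{indexthm}. Finally, in a simple Lie algebra $r_A(p)$ can vanish only if $F_A^+(p)$ or $F_A^-(p)$ does.

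For harmonic spheres in Lie groups, Krantz's variation even rules out stable cones. In Section \ref{cones} we derive the Yang--Mills form of his cone stability inequality, and we show that here the corresponding statement is false.

\section{Acknowledgments}
The reduction of cone stability to Hardy's inequality follows \cite{Kra26a} and \cite{SU84}. Testing with solutions of a Dirac equation and averaging over the quaternions is an idea of Taubes \cite{Tau83}. The passage from vanishing second variation to an algebraic condition on the curvature goes back to \cite{BL81}. To our knowledge, the use of a pole and the residue formula \eqref{residue} are new. The proof does not use the results of \cite{Ste10} or \cite{GX26}.

\section{Preliminaries and Notation}
Let $G$ be a compact connected Lie group with an invariant inner product on $\fg$, and let $P\to S^4$ be a principal $G$-bundle. Let $A$ be a smooth connection with curvature $F=F^++F^-$. Its energy is
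\begin{align}
\YM(A)=\frac12\int_{S^4}|F|^2,\qquad |F|^2=\sum_{i<j}|F_{ij}|^2.
\end{align}
We assume throughout that $A$ is Yang--Mills. By the Bianchi identity, this means that $d_AF^+=d_AF^-=0$.

For $a,c\in\Omega^1(\fg_P)$ we put $[a\wedge c]_{ij}=[a_i,c_j]-[a_j,c_i]$, which is symmetric in $a$ and $c$. Then $F_{A+a}=F+d_Aa+\frac12[a\wedge a]$, so the second variation is
\begin{align}
I(a,c)=\int_{S^4}\ip{d_Aa}{d_Ac}+\ip{F}{[a\wedge c]}.
\end{align}
We write $I(a)=I(a,a)$. The difference $\|F^+\|^2-\|F^-\|^2$ does not depend on the connection, so for either choice of sign
\begin{align}\label{half}
I(a,c)=2\int_{S^4}\ip{d_A^\pm a}{d_A^\pm c}+\ip{F^\pm}{[a\wedge c]}.
\end{align}
The form $I$ is conformally invariant and extends continuously to $W^{1,2}$. It vanishes on gauge directions, because for $\xi\in\Omega^0(\fg_P)$
\begin{align}\label{gauge}
I(d_A\xi,c)=2\int_{S^4}\langle F^+\wedge d_A[\xi,c]\rangle=0.
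\end{align}
This computation only needs $\xi$ to be smooth near the support of the smooth form $c$.

\begin{definition}
The index $\ind(A)$ is the largest dimension of a subspace of $\Omega^1(\fg_P)$ on which $I$ is negative definite. We call $A$ weakly stable if $\ind(A)=0$.
\end{definition}

By density, using $W^{1,2}$ forms gives the same index. On the unit round sphere, the Weitzenb\"ock formula \cite{BL81} reads
\begin{align}\label{L}
I(a)+\|d_A^*a\|^2=(La,a)_{L^2},\qquad L=\nabla^*\nabla+3+2\mathcal R,
\end{align}
where $\ip{\mathcal Ra}{a}=\ip{F}{[a\wedge a]}$. Every $a$ decomposes orthogonally as $a'+d_A\xi$ with $d_A^*a'=0$, and then $I(a)=(La',a')_{L^2}$. Thus $\ind(A)$ is at most the number of negative eigenvalues of $L$. In particular, it is finite.

\section{Variations of Connections via Harmonic Spinors}\label{spinors}
From here through Section \ref{counting} we fix a point $p\in S^4$ and an oriented stereographic coordinate $y\in\BH$ centered at $p$. Since $I$ and $r_A(p)$ are conformally invariant, we may replace the round metric by a conformal metric which equals $|dy|^2$ near $p$. We do so.

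We regard the half-spinor bundles $S^\pm$ as real bundles of rank four. A local spin frame identifies each of $TS^4$, $S^+$, and $S^-$ with $\BH$, with oriented orthonormal basis $(e_0,e_1,e_2,e_3)=(1,\mathbf i,\mathbf j,\mathbf k)$. Clifford multiplication $S^-\to S^+$ by a vector $X$ is left multiplication by $X$. The coupled Dirac operator is
\begin{align}
D\psi=\sum_ie_i\nabla_i\psi,\qquad\psi\in\Gamma(S^-\otimes_\BR\fg_P).
\end{align}
Right multiplication by quaternions is globally defined on $S^\pm$ and commutes with $D$. We let
\begin{align}
Z^-=\ker D\subseteq\Gamma(S^-\otimes\fg_P),\qquad Z^+=\ker D^*\subseteq\Gamma(S^+\otimes\fg_P).
\end{align}
All dimensions will be real dimensions. We will use the identity
\begin{align}\label{quat}
\sum_{l=0}^3\bar u_l\,x\,u_l=4\operatorname{Re}x\qquad(x\in\BH),
\end{align}
valid for any orthonormal basis $u_0,\dots,u_3$ of $\BH$. The left side is a trace, so it is enough to check this for the basis $e_l$.

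The two-forms $\omega_\alpha(X,Y)=\ip{e_\alpha X}{Y}$, for $\alpha=1,2,3$, span $\Lambda^+$. Write $F^+=\sum_\alpha\omega_\alpha\otimes F_\alpha$ and $K_\alpha=\ad F_\alpha$, so that $\fz^+=\bigcap_\alpha\ker K_\alpha$. Define a symmetric operator on $\BH\otimes\fg$ by
\begin{align}
\cF=\sum_{\alpha=1}^3e_\alpha\otimes K_\alpha,
\end{align}
where $e_\alpha$ acts by left multiplication. We identify a one-form $a$ with $\sum_ie_i\otimes a_i\in\BH\otimes\fg$. Then
\begin{align}\label{Fform}
\ip{F^+}{[a\wedge c]}=\sum_{i,j}\ip{[F_{ij}^+,a_i]}{c_j}=\ip{\cF a}{c}.
\end{align}
By \eqref{quat}, for any orthonormal basis $u_l$ acting on the left,
\begin{align}\label{avg}
\sum_l\bar u_l\,\cF\,u_l=0,\qquad\sum_l\bar u_l\,\bar e_\alpha\cF\,u_l=4K_\alpha.
\end{align}

\begin{definition}
A section $\tau$ of $S^+$ is a twistor spinor if there is a section $\sigma$ of $S^-$ such that $\nabla_X\tau=X\sigma$ for all $X$.
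\end{definition}

This equation is conformally invariant. The solution $\tau=y$ on flat $\BH$ extends to a twistor spinor on $S^4$, which corresponds to a nonzero constant spinor in the opposite stereographic chart; see \cite[Chapter 1]{BFGK91}. We fix this $\tau$. It vanishes only at $p$, and it equals $y$ near $p$.

To a section $\psi$ of $S^-\otimes\fg_P$ we associate the $\fg_P$-valued one-form
\begin{align}
a_\psi(X)=\ip{X\psi}{\tau},\qquad\text{that is,}\qquad a_\psi=\tau\bar\psi.
\end{align}
Here the inner product and the conjugation act only on the spinor factor.

\begin{lemma}\label{algebra}
The following hold on $S^4\setminus\{p\}$.
\begin{enumerate}
\item If $D\psi=0$, then $d_A^+a_\psi=0$.
\item $\sum_l\ip{\cF a_{\psi e_l}}{a_{\psi e_l}}=0$ at every point.
\item If $\cF a_{\psi e_l}=0$ at a point for $l=0,\dots,3$, then $\psi\in S^-\otimes\fz^+$ at that point.
\end{enumerate}
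\end{lemma}

\begin{proof}
For (1), we differentiate $a_\psi$ and use the twistor equation:
\begin{align}
\ip{\omega_\alpha}{d_Aa_\psi}&=\sum_i(\nabla_ia_\psi)(e_\alpha e_i)\\
&=\ip{e_\alpha D\psi}{\tau}+\sum_i\ip{e_\alpha e_i\psi}{e_i\sigma}.\nonumber
\end{align}
The first term is zero by assumption. The second is zero because $\sum_i\bar e_ie_\alpha e_i=0$.

Next, $a_{\psi e_l}=u_la_\psi$, where the quaternions $u_l=\tau\bar e_l\tau^{-1}$ form an orthonormal basis. So (2) is the first identity in \eqref{avg}. Under the assumption of (3), the second identity gives $K_\alpha a_\psi=0$. Since $\tau\neq0$, we get $K_\alpha\psi=0$ for every $\alpha$.
\end{proof}

\section{Harmonic Spinors with a Pole}
We now enlarge our supply of solutions to the Dirac equation. Near $p$ we use the flat spin frame and a radial gauge, so that $|A|\leq C|y|$. Fix a cutoff function $\beta$ which is supported in this neighborhood and equals one near $p$. For $\nu\in(S^+\otimes\fg_P)_p=\BH\otimes\fg$, set
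\begin{align}
\Phi_\nu(y)=\frac{\bar y\,\nu}{|y|^4}.
\end{align}
This is the Cauchy kernel of the flat Dirac operator, so $\sum_ie_i\partial_i\Phi_\nu=0$ for $y\neq0$.

\begin{definition}
Let $\cH$ be the space of smooth solutions of $D\psi=0$ on $S^4\setminus\{p\}$ such that, for some $\nu$,
\begin{align}\label{asymp}
|\psi-\Phi_\nu|+|y|\,|\nabla(\psi-\Phi_\nu)|=O(|y|^{-4/3})\qquad\text{as }y\to0.
\end{align}
The element $\nu$ is determined by $\psi$. We call it the residue and write $\nu=\res\psi$.
\end{definition}

If $\psi\in\cH$ and $q\in\BH$, then $\psi q\in\cH$ and $\res(\psi q)=(\res\psi)q$.

\begin{proposition}\label{poles}
The kernel of $\res$ is $Z^-$. Its image contains every $\nu$ such that $\ip{\nu}{\chi(p)}=0$ for all $\chi\in Z^+$.
\end{proposition}

\begin{proof}
Clearly $Z^-\subseteq\ker\res$. If $\res\psi=0$, then $\psi=O(|y|^{-4/3})$. Cutting off at radius $\epsilon$ produces an error of size $O(\epsilon^{5/3})$ in the weak form of the equation. So $\psi$ is a weak solution across $p$, and it is smooth by elliptic regularity.

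Now let $\nu$ be orthogonal to all $\chi(p)$, and define $f=D(\beta\Phi_\nu)$ on $S^4\setminus\{p\}$. Near $p$ we have $f=\sum_ie_i[A_i,\Phi_\nu]$. Hence $|f|+|y||\nabla f|\leq C|y|^{-2}$, and in particular $f\in L^{12/7}$. For $\chi\in Z^+$, Green's formula gives
\begin{align}
\int_{S^4}\ip f\chi=-\lim_{\epsilon\to0}\int_{|y|=\epsilon}\Big\langle\frac{y}{|y|}\Phi_\nu,\chi\Big\rangle=-2\pi^2\ip{\nu}{\chi(p)}=0.
\end{align}
By the Fredholm alternative, there is $\psi'\in W^{1,12/7}\subseteq L^3$ with $D\psi'=-f$. It is smooth away from $p$. We rescale the annulus $\{\rho/2<|y|<2\rho\}$ to unit size and apply interior elliptic estimates. On $|y|=\rho$ this yields
\begin{align}
|\psi'|+\rho|\nabla\psi'|\leq C\big(\rho^{-4/3}\|\psi'\|_{L^3}+\rho^{-1}\big).
\end{align}
Therefore $\psi=\beta\Phi_\nu+\psi'$ lies in $\cH$ and has residue $\nu$.
\end{proof}

\section{Computing the Second Variation}
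Let $\psi\in\cH$ have residue $\nu=\sum_ie_i\otimes\nu_i$. The form $a_\psi$ grows like $|y|^{-2}$, so it is not in $W^{1,2}$ unless $\nu=0$. The key observation is that its leading term is exact. Set
\begin{align}
\ell=\sum_iy_i\nu_i,\qquad\xi_\nu=-\frac{\ell}{|y|^2}.
\end{align}
From $y\bar\nu+\nu\bar y=2\ell$ we find
\begin{align}\label{exact}
y\,\overline{\Phi_\nu}=\frac{y\bar\nu y}{|y|^4}=\frac{2y\,\ell}{|y|^4}-\frac{\nu}{|y|^2}=d\xi_\nu.
\end{align}
We can therefore remove the singularity by an infinitesimal gauge transformation. Our variation is
\begin{align}
b_\psi=a_\psi-d_A(\beta\xi_\nu).
\end{align}
It depends linearly on $\psi$ over $\BR$. Near $p$, \eqref{exact} gives $b_\psi=y\,\overline{(\psi-\Phi_\nu)}-[A,\xi_\nu]$. By \eqref{asymp} and $|A|\le C|y|$, we have $|b_\psi|+|y||\nabla b_\psi|=O(|y|^{-1/3})$. Thus $b_\psi\in W^{1,2}$.

\begin{proposition}\label{hessian}
Let $\psi\in\cH$ have residue $\nu$. For every $c\in W^{1,2}$,
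\begin{align}\label{polar}
I(b_\psi,c)=2\int_{S^4}\ip{\cF a_\psi}{c}.
\end{align}
Moreover,
\begin{align}\label{residue}
\sum_{l=0}^3I(b_{\psi e_l})=4\pi^2\ip{\cF(p)\nu}{\nu}.
\end{align}
\end{proposition}

\begin{proof}
Write $a=a_\psi$ and $\xi=\beta\xi_\nu$. First let $c$ be smooth and zero near $p$. The term $d_A\xi$ contributes nothing by \eqref{gauge}, and $d_A^+a=0$ by Lemma \ref{algebra}(1). So \eqref{polar} follows from \eqref{half} and \eqref{Fform}. Such forms $c$ are dense in $W^{1,2}$, since a point has zero capacity. Both sides of \eqref{polar} are continuous in $c$, because $a\in L^{4/3}$ and $W^{1,2}\subseteq L^4$. This proves \eqref{polar}.

We now take $c=b_\psi$. Let $B_\epsilon=\{|y|<\epsilon\}$ and $M_\epsilon=S^4\setminus B_\epsilon$. Then
\begin{align}\label{split}
\frac12I(b_\psi)=\lim_{\epsilon\to0}\left(\int_{M_\epsilon}\ip{\cF a}{a}-\int_{M_\epsilon}\langle F^+\wedge[a\wedge d_A\xi]\rangle\right).
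\end{align}
The second integrand is exact. Indeed, $d_AF^+=0$ and $d_A^+a=0$, so
\begin{align}
d\langle F^+\wedge[a,\xi]\rangle&=\langle F^+\wedge[d_Aa,\xi]\rangle-\langle F^+\wedge[a\wedge d_A\xi]\rangle\\
&=-\langle F^+\wedge[a\wedge d_A\xi]\rangle.\nonumber
\end{align}
Orienting the small sphere as the boundary of $B_\epsilon$, we obtain
\begin{align}\label{bdry}
-\int_{M_\epsilon}\langle F^+\wedge[a\wedge d_A\xi]\rangle=-\int_{\partial B_\epsilon}\langle F^+\wedge[a,\xi_\nu]\rangle.
\end{align}
On $\partial B_\epsilon$ we have $F^+=F^+(p)+O(\epsilon)$, $a=d\xi_\nu+O(\epsilon^{-1/3})$, and $\xi_\nu=O(\epsilon^{-1})$. So we may replace $F^+$ by $F^+(p)$ and $a$ by $d\xi_\nu$, at the cost of an error $O(\epsilon)$. The restriction of $[d\xi_\nu,\xi_\nu]$ to $\partial B_\epsilon$ agrees with that of $\epsilon^{-4}[d\ell,\ell]$. Also $d[d\ell,\ell]=-[\nu\wedge\nu]$, where we view $\nu$ as the constant one-form $d\ell$. By Stokes' theorem, the right side of \eqref{bdry} is
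\begin{align}
\epsilon^{-4}\int_{B_\epsilon}\langle F^+(p)\wedge[\nu\wedge\nu]\rangle+O(\epsilon)=\frac{\pi^2}{2}\ip{\cF(p)\nu}{\nu}+O(\epsilon).
\end{align}
Substituting into \eqref{split}, we arrive at
\begin{align}
I(b_\psi)=2\lim_{\epsilon\to0}\int_{M_\epsilon}\ip{\cF a_\psi}{a_\psi}+\pi^2\ip{\cF(p)\nu}{\nu}.
\end{align}
Apply this to each $\psi e_l$ and add. The four integrands cancel pointwise by Lemma \ref{algebra}(2). The four residue terms are equal, because $\cF(p)$ commutes with right multiplication. This gives \eqref{residue}.
\end{proof}

\section{Estimating the Index}\label{counting}
Two things could go wrong when we use \eqref{residue}. Elements of $Z^+$ obstruct the existence of poles, and some of our variations may be null directions rather than negative ones. We keep track of both with the spaces
\begin{align}
Z_0^\pm=\{\chi\in Z^\pm:\chi(x)\in S^\pm\otimes\fz_x^\mp\text{ for all }x\in S^4\}.
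\end{align}
Let $z^\pm=\dim Z^\pm-\dim Z_0^\pm$.

\begin{proposition}\label{count}
We have $4\ind(A)\geq r_A(p)+|z^+-z^-|$.
\end{proposition}

\begin{proof}
Write $r=r_A(p)$. We will prove that
\begin{align}\label{oneside}
4\ind(A)\geq r+z^--z^+.
\end{align}
Reversing the orientation exchanges $z^+$ with $z^-$ and does not change $r$ or $\ind(A)$. So the proposition follows from \eqref{oneside}.

We begin by choosing the residues. Let $U$ be a complement of $\fm_p^-\cap\fz_p^+$ in $\fm_p^-$. Then
\begin{align}\label{U}
\dim U=r,\qquad U\perp\fz_p^-,\qquad U\cap\fz_p^+=0.
\end{align}
Consider the quadratic form $R(\nu)=\ip{\cF(p)\nu}{\nu}$ on $\BH\otimes U$. Diagonalize it to write $\BH\otimes U=V\oplus\Pi$, with $R$ positive definite on $V$ and $R\leq0$ on $\Pi$. By \eqref{avg}, $\sum_lR(e_l\nu)=0$ for every $\nu$. So the four vectors $e_l\nu$ cannot all lie in $V$ unless $\nu=0$. In other words, the four subspaces $\bar e_lV$, each of codimension $\dim\Pi$, intersect trivially in a space of dimension $4r$. Therefore $\dim\Pi\geq r$.

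Next, let $H=\{\psi\in\cH:\res\psi\in\Pi\}$. If $\chi\in Z_0^+$, then $\chi(p)\in\BH\otimes\fz_p^-$, which is orthogonal to $\Pi$ by \eqref{U}. So the condition in Proposition \ref{poles} amounts to at most $z^+$ linear equations on $\Pi$. It follows that
\begin{align}\label{dimH}
\dim H\geq\dim Z^-+r-z^+.
\end{align}

Now choose a subspace $N$ of dimension $\ind(A)$ on which $I$ is negative definite. Let $N^\perp$ be its $I$-orthogonal complement in $W^{1,2}$. Then $W^{1,2}=N\oplus N^\perp$, and $I\geq0$ on $N^\perp$ by maximality. Set
\begin{align}
H_0=\{\psi\in H:b_{\psi e_l}\in N^\perp\text{ for }l=0,\dots,3\}.
\end{align}
This subspace has codimension at most $4\ind(A)$ in $H$. We claim that $H_0\subseteq Z_0^-$.

Let $\psi\in H_0$ have residue $\nu$. The four numbers $I(b_{\psi e_l})$ are nonnegative, and their sum is $4\pi^2R(\nu)\leq0$ by \eqref{residue}. So they all vanish. By the Cauchy--Schwarz inequality on $N^\perp$, each $b_{\psi e_l}$ is $I$-orthogonal to $N^\perp$, and hence to all of $W^{1,2}$. Then \eqref{polar} shows that $\cF a_{\psi e_l}=0$ on $S^4\setminus\{p\}$. By Lemma \ref{algebra}(3),
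\begin{align}\label{killed}
K_\alpha\psi=0\quad\text{on }S^4\setminus\{p\},\qquad\alpha=1,2,3.
\end{align}
Multiply \eqref{killed} on the left by $|y|^2y$ and let $y\to0$. By \eqref{asymp} we get $K_\alpha(p)\nu=0$. Thus $\nu\in\BH\otimes(U\cap\fz_p^+)$, and $\nu=0$ by \eqref{U}. So $\psi\in Z^-$ by Proposition \ref{poles}, and \eqref{killed} says that $\psi\in Z_0^-$. This proves the claim.

Combining the claim with \eqref{dimH}, we obtain
\begin{align}
4\ind(A)\geq\dim H-\dim Z_0^-\geq r+z^--z^+,
\end{align}
which is \eqref{oneside}.
\end{proof}

\section{Proof of the Main Theorem}
We will use Aronszajn's unique continuation theorem \cite{Aro57} in the following form. On a connected manifold, a solution of $\nabla^*\nabla s+Ts=0$, with $T$ a smooth bundle endomorphism, vanishes identically if it vanishes on a nonempty open set. By the Weitzenb\"ock formulas, this applies to $F^\pm$ and to harmonic spinors.

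\begin{proof}[Proof of Theorem \ref{indexthm}]
The bound \eqref{indexbound} is contained in Proposition \ref{count}. Suppose that $\fz_p^+=\fz_p^-=0$. Then $r_A(p)=\dim G$. The centralizers also vanish near $p$, so $Z_0^\pm=0$ by unique continuation. By the Atiyah--Singer theorem, the Dirac operator coupled to $\fg_P\otimes\mathbb C$ has complex index $\pm\frac12p_1(\fg_P)=\pm2h^\vee k$; see \cite{AHS78}. Hence $|z^+-z^-|=4h^\vee|k|$, and Proposition \ref{count} gives \eqref{chargebound}.
\end{proof}

The last ingredient is a standard fact about Lie algebras.

\begin{lemma}\label{lie}
Let $X$ be a nonzero element of a compact simple Lie algebra $\fg$. Then $[X,\fg]$ generates $\fg$ as a Lie algebra.
\end{lemma}

\begin{proof}
Let $\mathfrak h\neq0$ be the subalgebra generated by $[X,\fg]$. The centralizer $\ker\ad X$ preserves $[X,\fg]$, so it normalizes $\mathfrak h$. The subspace $[X,\fg]$ also normalizes $\mathfrak h$. Since $\fg=\ker\ad X\oplus[X,\fg]$, we see that $\mathfrak h$ is an ideal.
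\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ be simple and let $A$ be weakly stable. By Theorem \ref{indexthm}, $r_A(p)=0$ for every $p$. This says that $\fm_p^+\subseteq\fz_p^-$. Suppose that $F^+(p)\neq0$. Then $\fm_p^+$ generates $(\fg_P)_p$ by Lemma \ref{lie}. Since $\fz_p^-$ is a subalgebra, it is the whole fiber, and so $F^-(p)=0$. Thus $F^-$ vanishes on the open set $\{F^+\neq0\}$. If this set is empty, then $A$ is anti-self-dual. Otherwise $F^-\equiv0$ by unique continuation, and $A$ is self-dual.

Now let $G$ be compact and connected. The center and the simple ideals $\fg_j$ of $\fg$ give an orthogonal parallel splitting of $\fg_P$. The central part of $F$ is a harmonic two-form on $S^4$, so it is zero. Let $F_j$ be the part in $\fg_j$. If $A$ is weakly stable, then $\fm_p^+\subseteq\fz_p^-$ as before, and $\fm_p^+$ contains $[X,\fg_j]$ for each component $X$ of $F_j^+(p)$. The same argument shows that $F_j$ is self-dual or anti-self-dual.

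Conversely, every connection on $P$ has energy at least
\begin{align}
\frac12\sum_j\Big|\,\|F_j^+\|^2-\|F_j^-\|^2\,\Big|.
\end{align}
This number depends only on $P$, by Chern--Weil theory. A Yang--Mills connection for which each $F_j$ is self-dual or anti-self-dual attains it. Such a connection is therefore an absolute minimizer, and in particular it is weakly stable.
\end{proof}

\section{Examples of Connections with the Least Possible Index}\label{examples}
We now return to the unit round metric and check that \eqref{indexbound} is sharp. Recall that the Levi-Civita connection is self-dual on $S^+$ and anti-self-dual on $S^-$ \cite{AHS78}.

\begin{proposition}\label{sharp}
Let $m,n\geq1$, and let $A$ be the Levi-Civita connection on $(S^+)^{\oplus m}\oplus(S^-)^{\oplus n}$, viewed as an $\Sp(m+n)$-connection. Then $r_A\equiv4mn$ and $\ind(A)=mn$.
\end{proposition}

\begin{proof}
Since $\operatorname{Hom}_\BH(S^-,S^+)=TS^4$, we have a parallel splitting
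\begin{align}
\fg_P=\mathfrak{sp}\big((S^+)^{\oplus m}\big)\oplus\mathfrak{sp}\big((S^-)^{\oplus n}\big)\oplus(TS^4)^{\oplus mn}.
\end{align}
The space $\fm^+$ is the sum of the third summand and a subspace of the first. The space $\fm^-$ is the sum of the third summand and a subspace of the second. So $r_A=4mn$, and $\ind(A)\geq mn$ by Theorem \ref{indexthm}.

The operator $L$ in \eqref{L} preserves this splitting. On each of the first two summands one of $F^\mp$ acts trivially, so $L\geq0$ there by \eqref{half}. A one-form with values in a copy of $TS^4$ is a two-tensor $a_{ij}$, and
\begin{align}
\ip{\mathcal Ra}{a}=\sum_{i,j}a_{ij}a_{ji}-\Big(\sum_ia_{ii}\Big)^2.
\end{align}
Thus $\mathcal R$ equals $1$ on trace-free symmetric tensors, $-1$ on skew tensors, and $-3$ on multiples of the metric. So $L$ is positive on the first two kinds. On the third it acts as $-\Delta-3$ on functions, with eigenvalues $-3,1,\dots$. Each copy of $TS^4$ therefore contributes exactly one negative eigenvalue, and $\ind(A)\leq mn$.
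\end{proof}

\begin{remark}\label{constant}
The negative direction in this example is the identity $\theta$ of $TS^4$. Like the flag factor in \cite{Kra26a}, it has constant length. It satisfies $I(\theta)=-3\|\theta\|^2$.
\end{remark}

\section{Cone Stability Inequality and Examples of Stable Cones}\label{cones}
The pullback $\widetilde A$ of $A$ under $x\mapsto x/|x|$ is a Yang--Mills connection on $\BR^5\setminus\{0\}$ of locally finite energy in $\BR^5$. We call it the cone over $A$.

\begin{definition}
We say that $A$ is cone stable if the second variation of $\widetilde A$ is nonnegative on all smooth one-forms with compact support in $\BR^5\setminus\{0\}$.
\end{definition}

\begin{proposition}\label{coneineq}
The connection $A$ is cone stable if and only if
\begin{align}\label{cone}
I(a)+\tfrac14\|a\|^2\geq0\qquad\text{for all }a\in\Omega^1(\fg_P).
\end{align}
\end{proposition}

\begin{proof}
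Put $|x|=e^t$, and write a variation as $a(t)+\phi(t)\,dt$. Its second variation is
\begin{align}
\int_\BR e^t\big(\|\dot a-d_A\phi\|^2+I(a)\big)\,dt.
\end{align}
Let $u(t)=e^{t/2}\big(a(t)+d_A\int_t^\infty\phi\big)$. This vanishes for large $t$ and decays exponentially as $t\to-\infty$. By \eqref{gauge}, the second variation equals
\begin{align}
\int_\BR\big(\|\dot u-\tfrac12u\|^2+I(u)\big)\,dt=\int_\BR\big(\|\dot u\|^2+\tfrac14\|u\|^2+I(u)\big)\,dt.
\end{align}
So \eqref{cone} implies cone stability. For the converse, take $\phi=0$ and $u(t)=\eta(t/T)a$ with $0\neq\eta\in C_c^\infty(\BR)$, and let $T\to\infty$.
\end{proof}

By Remark \ref{constant}, the connections of Proposition \ref{sharp} are not cone stable. However, the negative eigenvalue can be made as small as we like by moving the two instantons apart.

\begin{theorem}\label{conethm}
There is a cone stable Yang--Mills $\Sp(2)$-connection on $S^4$ which is neither self-dual nor anti-self-dual, and whose cone is stationary in $\BR^5$.
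\end{theorem}

\begin{proof}
Let $A_\lambda^+$ be the self-dual $\Sp(1)$-instanton of \cite{BPST75} with scale $\lambda$, centered at the north pole. Let $A_\lambda^-$ be its pullback by the antipodal map, which is anti-self-dual. Set $A_\lambda=A_\lambda^+\oplus A_\lambda^-$. In a stereographic coordinate $y$ centered at the north pole,
\begin{align}
|F_{A_\lambda}^+|=c\,\frac{\lambda^2(1+|y|^2)^2}{(\lambda^2+|y|^2)^2}.
\end{align}
So as $\lambda\to0$, we have $|F^+_{A_\lambda}|=O(\lambda^2)$ outside any neighborhood of the north pole. Likewise, $|F^-_{A_\lambda}|=O(\lambda^2)$ outside any neighborhood of the south pole. In the usual singular gauges, $A_\lambda$ converges smoothly to the product connection on compact sets away from the poles.

Let $\mu_\lambda$ be the lowest eigenvalue of the operator $L$ for $A_\lambda$, with an eigenform $a_\lambda$ of unit $L^2$ norm. We claim that $\liminf_{\lambda\to0}\mu_\lambda\geq0$. Choose smooth functions with $\zeta_1^2+\zeta_2^2=1$, such that $\zeta_1=0$ near the south pole and $\zeta_2=0$ near the north pole. Their differentials are supported in a compact set $\Sigma$ that avoids the poles. Apply \eqref{half} to $\zeta_1a_\lambda$ with the minus sign, and to $\zeta_2a_\lambda$ with the plus sign. With \eqref{L}, this gives $(L\zeta_ia_\lambda,\zeta_ia_\lambda)_{L^2}\geq-C\lambda^2$. Hence
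\begin{align}\label{ims}
\mu_\lambda&=\sum_i(L\zeta_ia_\lambda,\zeta_ia_\lambda)_{L^2}-\sum_i\int_{S^4}|d\zeta_i|^2|a_\lambda|^2\\
&\geq-C\lambda^2-C\int_\Sigma|a_\lambda|^2.\nonumber
\end{align}
In particular, $\mu_\lambda$ is bounded below. If the claim fails, then $\mu_\lambda\to\mu<0$ along a sequence. By interior estimates, a subsequence of $a_\lambda$ converges smoothly away from the poles to a $\fg$-valued one-form $a\in L^2$. It satisfies $(\Delta_H-\mu)a=0$ away from the poles, where $\Delta_H$ is the Hodge Laplacian.

The distribution $(\Delta_H-\mu)a$ lies in $W^{-2,2}$ and is supported at two points. In dimension four such a distribution must be zero, as the Fourier transform shows. Since $\Delta_H\geq0$, we conclude that $a=0$. But then \eqref{ims} gives $\mu\geq0$, a contradiction. This proves the claim.

Fix $\lambda$ so small that $\mu_\lambda\geq-\frac14$. For any $a$, with coclosed part $a'$, we have
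\begin{align}
I(a)=(La',a')_{L^2}\geq-\tfrac14\|a'\|^2\geq-\tfrac14\|a\|^2.
\end{align}
So $A_\lambda$ is cone stable by Proposition \ref{coneineq}.

It remains to check stationarity. The stress-energy tensor $\frac12|F|^2\delta_{ij}-\sum_k\ip{F_{ik}}{F_{jk}}$ of the cone is divergence free away from the origin. Pair it with the derivative of a compactly supported vector field $X$, and integrate by parts outside a small ball. The curvature has no radial component, so the boundary term converges to a multiple of
\begin{align}
\int_{S^4}|F_{A_\lambda}|^2\ip{x}{X(0)}.
\end{align}
This vanishes because $|F_{A_\lambda}|^2$ is invariant under the antipodal map.
\end{proof}

By Theorem \ref{main}, the connection in Theorem \ref{conethm} is unstable on $S^4$. Thus the constant zero in the stability assumption of Theorem \ref{main} cannot be lowered to $-\frac14$. Since $\liminf\mu_\lambda\geq0$, it cannot be lowered to any other negative number either.

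\end{document}
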